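\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bh}{\mathbf h}

\begin{document}
\title{On the Waring--Goldbach problem for generic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
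For a polynomial sequence of degree $k$ without congruence obstructions,
$k+1$ summands are expected to suffice in Waring's problem, while the
square-root barrier of the circle method lies at $2k$. We prove that for
almost every real polynomial $P$ of large degree $k$ with positive leading
coefficient, every sufficiently large integer is a sum of $k+O(1)$ numbers
$\lfloor P(p)\rfloor$ with $p$ prime. If only the top $q$ coefficients of $P$
are generic, with $q$ large, then $k+O(k/q)$ summands suffice. The implied
constants are absolute.
\end{abstract}
\maketitle

\section{Introduction}

A set of integers is an \emph{asymptotic basis of order $s$} if every
sufficiently large integer is a sum of $s$ of its elements. Waring's problem
asks for the least order of the $k$-th powers, and the Waring--Goldbach
problem asks the same for $k$-th powers of primes, subject to the necessary
congruence conditions. Counting shows that at least $k+1$ summands are needed.
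The heuristics of Hardy and Littlewood predict that only congruences can force
a larger number.

This paper concerns the sequences
\begin{equation}\label{eq:P}
\lfloor P(p)\rfloor\quad(p\text{ prime}),\qquad
P(x)=\beta_kx^k+\dots+\beta_1x+\beta_0\in\R[x],\quad\beta_k>0.
\end{equation}
For typical real coefficients there are no congruence obstructions, so the
predicted order is $k+1$.

\subsection{Individual polynomials}
The number of summands in Waring's problem was only recently shown to be
$O(k)$, by Chow and Dietmann \cite{CD}; Davidson \cite{Da} obtains $6.22k$ for
large $k$. For primes, the best bound we know of is $(4+o(1))k\log k$. It goes
back to Hua, and its lower order terms were improved by Kumchev and Wooley
\cite{KW}.

For real polynomials, Freeman \cite{Fr} solved indefinite inequalities
$|\sum_iP_i(x_i)-\nu|<\epsilon$ in $(4+o(1))k\log k$ integer variables, and
Chow \cite{Ch} treated definite sums of shifted powers with asymptotically the
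same number. Bases formed by integer parts of more general functions were
studied by Chan, Kumchev and Wierdl \cite{CKW} and by Madritsch \cite{Ma}.

These numerical bounds all exceed $2k$. Even with square-root cancellation in
every exponential sum, estimating the minor arcs in absolute value requires
more than $2k$ variables.

\subsection{Metric results}
Br\"udern and Dietmann \cite{BD} proved the expected asymptotic formula for
$|\lambda_1x_1^k+\dots+\lambda_sx_s^k|<\epsilon$ for almost all indefinite
forms when $s>2k$. Sun, Wang and Zhao \cite{SWZ} recently reached $s\ge k+1$.
These theorems concern a single target value, whereas a basis has to reach
every large target. With variables of size $N$, an optimal variance estimate
shows that a given target is missed with probability about $N^{k-s}$ at most.
Since there are $N^k$ targets, the condition $s>2k$ reappears.

\subsection{Main results}
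\begin{defn}
For $P$ as in \eqref{eq:P}, let $H(P)$ be the least $s$ such that every
sufficiently large integer $n$ can be written as
\[
n=\lfloor P(p_1)\rfloor+\dots+\lfloor P(p_s)\rfloor
\qquad(p_1,\dots,p_s\text{ prime}).
\]
\end{defn}
Every $s\ge H(P)$ then has the same property, as one may append copies of the
prime $2$.

\begin{thm}\label{thm:all}
Let $k\ge10^8$. For almost every real polynomial $P$ of degree $k$ with
positive leading coefficient,
\[
k+1\le H(P)\le k+10^7.
\]
\end{thm}

Thus the predicted order is correct up to an absolute additive constant. The
upper bound applies a fortiori to the sequence
$(\lfloor P(x)\rfloor)_{x\ge1}$. Theorem \ref{thm:all} is the case $q=k$ of
the following result, in which most coefficients may be prescribed.

\begin{thm}\label{thm:main}
Let $10^8\le q\le k$, and fix arbitrary real numbers
$\beta_0,\dots,\beta_{k-q}$. For almost every
$(\beta_{k-q+1},\dots,\beta_k)\in\R^q$ with $\beta_k>0$,
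\[
k+1\le H(P)\le k+10^7\,\frac kq.
\]
\end{thm}

In particular, $(1+\epsilon)k$ primes suffice once $O(1/\epsilon)$
coefficients are generic. So the square-root barrier is broken in a family
whose dimension does not grow with the degree.

\begin{rem}
The constants have not been optimised. The method gives neither the exact value
$k+1$ nor an asymptotic formula for the number of representations.
\end{rem}

\subsection{Application: Diophantine inequalities in primes}
The same number of variables suffices for the corresponding definite
inequality.

\begin{cor}\label{cor:gaps}
In the setting of Theorem \ref{thm:main}, let $s\ge k+10^7k/q$. For almost
every choice of the top $q$ coefficients with $\beta_k>0$, every $\epsilon>0$
and every sufficiently large real $\nu$, there are primes $p_1,\dots,p_s$ with
\[
|P(p_1)+\dots+P(p_s)-\nu|<\epsilon.
\]
\end{cor}

\section{Outline of the argument}

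Let $L$ be of size $k/q$. The proof has three parts.
\begin{enumerate}
\item We construct a set $\cX$ of $N^{k-O(L)}$ tuples of primes up to $N$, and
show that for most $P$ no integer is represented by more than $N^{O(L)}$ of
them.
\item We show that $O(L)$ further primes turn this upper bound into a positive
lower bound, valid for every target in a long range.
\item We apply the Borel--Cantelli lemma.
\end{enumerate}

The first two parts rest on one counting lemma. By an inverse Vandermonde
bound, the power sums of a signed measure with few atoms cannot all be small.
We combine this repulsion with the diminishing ranges of Hardy and Littlewood,
placing several variables in each range as in Vinogradov's treatment of
systems of equations.

For the first part, suppose that some integer has many representations. Their
vectors of power sums then contain an approximate linear relation with at
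least seven terms, all with comparable coefficients. The counting lemma shows
that such relations are so rare that, for most $P$, none occurs among the
representations of any integer.

For the second part, we take the new primes slightly larger than $N$. Then $P$
can be perturbed so that its values at the new primes move a lot, while its
values on $\cX$ hardly move. For one group of new variables, a variance bound
gives a failure probability which is a power of $N^{-L}$. This is too large to
sum over all targets. However, about $q$ groups, chosen in disjoint intervals,
behave as if they were independent, so that they all fail with probability
$O(N^{-3k})$. As in the median trick of statistics, a single successful group
is then easy to find, and one is all we need.

\section{Preliminaries}

\subsection{Notation}\label{ss:notation}
We replace $q$ by $\lfloor q/10\rfloor$. By Fubini's theorem, the upper bound
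in Theorem \ref{thm:main} follows if we assume
\[
10^7\le q\le k/10,\qquad L:=\lceil13k/q\rceil,
\]
and prove that $H(P)\le k+24000L$ almost everywhere. Note that
$130\le L\le14k/q\le k/10^5$.

\begin{itemize}
\item Put $\cM=\{k-q+1,\dots,k\}$, so that $m\ge0.9k$ for $m\in\cM$. The lower
coefficients are fixed, and $P$ is identified with
$(\beta_m)_{m\in\cM}\in\R^q$.
\item $N$ is a large power of $2$, and $P$ ranges over a bounded set. Implied
constants may depend on this set, on $k$ and on the fixed coefficients. A
property holds for \emph{most} $P$ if, in each bounded set, it fails on a set
of measure $O(1/N)$.
\item For a tuple $\bx$, write $P(\bx)=\sum_iP(x_i)$ and
$[P](\bx)=\sum_i\lfloor P(x_i)\rfloor$.
\item We write $e(z)=e^{2\pi iz}$, and $\|z\|$ is the distance from $z$ to
$\Z$.
\item $b=(b_m)_{m\in\cM}$ is a uniformly random point of $[-1,1]^q$.
\item $\omega\ge0$ is a fixed Schwartz function with $\omega\ge1$ on $[-1,1]$
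and $\operatorname{supp}\widehat\omega\subseteq[-1,1]$.
\end{itemize}

If $Q$ is a random polynomial in the monomials $x^m$, $m\in\cM$, then for
every Borel set $E\subseteq\R^q$, Fubini's theorem gives
\begin{equation}\label{eq:fubini}
|E|=\int_{\R^q}\Pr(P_0+Q\in E)\,dP_0.
\end{equation}

About the primes we use only the prime number theorem and the following
consequence of Ingham's theorem \cite{In}: the prime after $p$ is
$p+O(p^{2/3})$.

\subsection{The ranges of the variables}
Fix disjoint closed intervals $I_1,\dots,I_{1000k^2}\subset[1/2,1]$ of
positive length. For integers $-33L\le a\le L$ put
\[
N_a=N^{1-20a/k}\in[N^{0.99},N^{1.01}].
\]
We call $N_aI_j\cap\Z$ a \emph{block of level $a$}. It contains
$\gg N_a/\log N$ primes, and hence at least $N^{0.98}$.

Choose $k-100L$ distinct blocks, spread as evenly as possible over the levels
$0,\dots,L-1$. Each of these levels receives at least $0.9k/L$ and at most
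$k/L\le q/13$ blocks. Let $\cX$ be the set of tuples consisting of one prime
from each chosen block. Then
\begin{equation}\label{eq:sizeX}
N^{k-120L}\le|\cX|\le N^{k-100L}.
\end{equation}
Finally, put
\[
\delta=N^{-21L},\qquad
\gamma(\bx)=\Bigl(\sum_i(x_i/N)^m\Bigr)_{m\in\cM}\in\R^q\quad(\bx\in\cX).
\]
The vectors $\gamma(\bx)$ have norm $O(1)$.

\section{Repulsion and linear relations}

The first lemma is a variant of the inverse Vandermonde bound of Technau and
Yesha \cite[Lemma 4.1]{TY}.

\begin{lem}\label{lem:rep}
Let $q'\le q$. Let $t_i$ be at most $q'$ distinct points of
$N_a^{-1}\Z\cap\bigcup_jI_j$, with at most $12$ in each $I_j$. Then for all
real $w_i$,
\[
\max_{k-q'<m\le k}\Bigl|\sum_iw_it_i^m\Bigr|\gg N_a^{-11}\max_i|w_i|.
\]
\end{lem}

\begin{proof}
Fix $i$ and let $G(t)=t^{k-q'+1}\prod_{j\ne i}(t-t_j)$. This is a combination
of the monomials $t^m$, $k-q'<m\le k$, with bounded coefficients. Hence the
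left-hand side is $\gg|\sum_jw_jG(t_j)|=|w_iG(t_i)|$. All factors of $G(t_i)$
have modulus $\gg1$, except for at most $11$ of modulus at least $1/N_a$.
\end{proof}

We deduce the counting lemma on which the rest of the paper depends.

\begin{lem}\label{lem:count}
Let $q'\le q$. Let $x_u$ be variables, each ranging over a block of level at
most $A$. Suppose that there are at most $q'/2$ variables on each level and at
most $6$ in each block. Let $\theta>0$, and let $\xi_u,v_m$ be real numbers
with $\theta\le|\xi_u|\le N^6\theta$. Then the number of solutions of
\begin{equation}\label{eq:system}
\Bigl|\sum_u\xi_ux_u^m-v_m\Bigr|\le\theta N^{-12}N_A^m\qquad(k-q'<m\le k)
\end{equation}
is $\ll\prod_BN_{a(B)}^{\lfloor n(B)/2\rfloor}$. Here $B$ runs over the
blocks, $a(B)$ is the level of $B$, and $n(B)$ is the number of variables
assigned to it.
\end{lem}

\begin{proof}
We choose the variables level by level, in increasing order of $a$. Suppose
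that those of level less than $a$ have been chosen, and fix one solution
$(x_u')$ extending this choice. Let $(x_u)$ be any other such solution, and
subtract the two systems. The variables of level greater than $a$ contribute
\[
\ll N^6\theta N_{a+1}^m=\theta N^{6-20m/k}N_a^m\le\theta N^{-12}N_a^m.
\]
Therefore
\[
\sum_{u\text{ of level }a}\xi_u\bigl((x_u/N_a)^m-(x_u'/N_a)^m\bigr)
\ll\theta N^{-12}\qquad(k-q'<m\le k).
\]
Collect equal points and apply Lemma \ref{lem:rep}. The total coefficient of
each point is $\ll\theta N_a^{11}N^{-12}=o(\theta)$. So no value can be taken
by exactly one of the $x_u$ of level $a$ and by none of the $x_u'$ of that
level. In a block $B$ of level $a$, the $x_u$ thus take at most
$\lfloor n(B)/2\rfloor$ values outside a fixed set of at most $6$ values. This
leaves $O(N_a^{\lfloor n(B)/2\rfloor})$ choices for that block.
\end{proof}

For coordinates of tuples in $\cX$ we take $A=L-1$, so that
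$N_A^m\ge N^{m-20L}$. When $\theta\gg1$, an error $O(\delta N^m)$ is then
admissible in \eqref{eq:system}. In particular, uniformly in $v\in\R^q$ and in
$|\lambda_1|,\dots,|\lambda_6|\asymp1$,
\begin{gather}
\#\{\bx\in\cX:\gamma(\bx)=v+O(\delta)\}\ll1,\label{eq:one}\\
\#\Bigl\{(\bx^1,\dots,\bx^6)\in\cX^6:
\sum_{i\le6}\lambda_i\gamma(\bx^i)=v+O(\delta)\Bigr\}\ll N^{3k}.\label{eq:six}
\end{gather}

To use \eqref{eq:six} we need relations whose coefficients are comparable. We
find them by an extremal choice of subset, in the spirit of Wolff's two-ends
reduction \cite{Wo}.

\begin{lem}\label{lem:relation}
Let $\cS\subseteq\cX$ with $|\cS|>N^{106L}$. Then there are $6\le d\le q$ and
$\bx^0,\dots,\bx^d\in\cS$ such that
\begin{equation}\label{eq:relation}
|\gamma(\bx^1)\wedge\dots\wedge\gamma(\bx^d)|\ge\delta^d,\qquad
\gamma(\bx^0)=\sum_{i=1}^d\lambda_i\gamma(\bx^i)+O(\delta),
\end{equation}
for some real $\lambda_i$ with $|\lambda_i|\asymp1$.
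\end{lem}

\begin{proof}
For $\cS'\subseteq\cS$, let $V(\cS')$ be the least volume of an ellipsoid
centred at $0$ that contains $\gamma(\cS')$ and the ball $B(0,\delta)$. Choose
$\cS'$ to maximise $|\cS'|^{kq}/V(\cS')$. Since $\delta^q\ll V\ll1$,
comparison with $\cS$ gives $|\cS'|\gg\delta^{1/k}|\cS|$, and so
$|\cS'|\ge|\cS|/N$.

Let $\rho_1\ge\dots\ge\rho_q$ be the semi-axes of the optimal ellipsoid, and
use orthonormal coordinates along them. Let $C$ be a large constant, let $d$
be the number of $i$ with $\rho_i\ge C\delta$, and put
$\pi(v)=(v_i/\rho_i)_{i\le d}$. The set $\gamma(\cS')$ is covered by
$O(\delta^{-d})$ balls of radius $\delta$. By \eqref{eq:one} we have
$|\cS'|\ll N^{21Ld}$, which forces $d\ge6$.

For a unit vector $\sigma\in\R^d$ let
\[
\cS''=\{\bx\in\cS':|\langle\sigma,\pi\gamma(\bx)\rangle|\le1/C\}.
\]
Both $\gamma(\cS'')$ and $B(0,\delta)$ lie in the part of the ellipsoid where
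$|\langle\sigma,\pi v\rangle|\le1/C$. Hence
$V(\cS'')\le2^{q/2}C^{-1}V(\cS')$. If $C$ is large enough in terms of $k$,
maximality gives $|\cS''|<|\cS'|/(q+1)$.

We may therefore choose $\bx^1,\dots,\bx^d\in\cS'$ successively, with each
$\pi\gamma(\bx^i)$ at distance more than $1/C$ from the span of its
predecessors. The wedge product in \eqref{eq:relation} then has norm at least
$C^{-d}\rho_1\cdots\rho_d\ge\delta^d$. We may also choose $\bx^0\in\cS'$ with
$\pi\gamma(\bx^0)$ at distance more than $1/C$ from each of the $d$
hyperplanes spanned by $d-1$ of these vectors. Write
$\pi\gamma(\bx^0)=\sum\lambda_i\pi\gamma(\bx^i)$. All these vectors have norm
at most $1$, so $C^{-1}\le|\lambda_i|\le C^d$. The remaining $q-d$ coordinates
of every $\gamma(\bx^i)$ are $O(\delta)$, and \eqref{eq:relation} follows.
\end{proof}

\section{An upper bound for the number of representations}

\subsection{Low frequencies}
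Put $J=\lfloor k/5\rfloor$ and
$S_P(\lambda)=|\cX|^{-1}\sum_{\bx\in\cX}e(\lambda P(\bx))$. Call $P$
\emph{regular} if
\[
\int_{N^{50L-k}\le|\lambda|\le N^{J-k}}|S_P(\lambda)|\,d\lambda\le N^{-k-1}.
\]

\begin{lem}\label{lem:regular}
Most $P$ are regular.
\end{lem}

\begin{proof}
Let $\Omega$ be bounded, let $50L\le j<J$ be an integer, and let
$N^{j-k}\le|\lambda|\le N^{j+1-k}$. Majorising the indicator of $\Omega$ by
$\prod_m\omega(\beta_m/C)$ with $C$ large, we get
\[
\int_\Omega|S_P(\lambda)|^2dP\ll|\cX|^{-2}\,\#\Bigl\{(\bx,\bx')\in\cX^2:
\Bigl|\sum_ix_i^m-\sum_i(x_i')^m\Bigr|\le N^{k-j}\ (m\in\cM)\Bigr\}.
\]
Let $r=\lceil4j/L\rceil\le0.9k/L$ and $q'=2r\le\min(q,j/2)$. For $m>k-q'$ we
have $N^{k-j}\le N^{m-j/2}\le\delta N^m$. Fix $\bx'$, and fix all coordinates
of $\bx$ except $r$ on each level. By Lemma \ref{lem:count}, only $O(1)$
choices of the remaining coordinates give a solution, out of at least
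$N^{0.98rL}\ge N^{3j}$. By Cauchy--Schwarz,
$\int_\Omega|S_P(\lambda)|\,dP\ll N^{-3j/2}$. Integrating over $\lambda$ and
summing over $j$ gives a total of $O(N^{-k-2})$, and Markov's inequality
finishes the proof.
\end{proof}

\subsection{Excluding popular values}
Call $P$ \emph{flat} if
\[
\#\{\bx\in\cX:[P](\bx)=n\}\le N^{106L}\qquad\text{for every }n\in\Z.
\]

\begin{prop}\label{prop:flat}
Most $P$ are flat.
\end{prop}

\begin{proof}
Let $U=N^{k-q}$ and $Q(x)=U\sum_{m\in\cM}b_m(x/N)^m$. The coefficients of $Q$
are at most $1$ in modulus, and $Q(\bx)=U\langle b,\gamma(\bx)\rangle$. Only
$O(N^k)$ integers $n$ can be represented. By \eqref{eq:fubini} and Lemma
\ref{lem:regular}, it suffices to fix $n$ and a regular $P_0$, and to show
that
\[
\cS=\{\bx\in\cX:[P_0+Q](\bx)=n\}
\]
has more than $N^{106L}$ elements with probability $O(N^{-k-1})$.

For a suitable constant $C\ge1$, the set $\cS$ is always contained in the
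non-random set $\cT=\{\bx\in\cX:|P_0(\bx)-n|\le CU\}$. By regularity and
\eqref{eq:sizeX},
\[
|\cT|\le\sum_{\bx\in\cX}\omega\Bigl(\frac{P_0(\bx)-n}{CU}\Bigr)
\ll|\cX|\,U\int_{|\lambda|\le1/U}|S_{P_0}(\lambda)|\,d\lambda
\ll UN^{-50L}\le U\delta^2.
\]

Fix $6\le d\le q$. We count the $(\bx^0,\dots,\bx^d)\in\cT^{d+1}$ that satisfy
\eqref{eq:relation}. There are at most $N^k$ choices of $\bx^0$ and
$|\cT|^{d-6}$ choices of the $\bx^i$ with $i>6$. The $\lambda_i$ may be
rounded to multiples of $\delta$, which leaves $O(\delta^{-d})$ choices. By
\eqref{eq:six}, the number of configurations is
\[
\ll N^{4k}\delta^{-d}(U\delta^2)^{d-6}.
\]
If a given configuration lies in $\cS$, then each
$\langle b,\gamma(\bx^i)\rangle$, $1\le i\le d$, lies in a prescribed interval
of length $O(1/U)$. By the bound on the wedge product, this has probability
$O((U\delta)^{-d})$. So by Lemma \ref{lem:relation},
\[
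\Pr(|\cS|>N^{106L})\ll N^{4k}(U\delta^2)^{-6}\le N^{-1.4k+252L}\le N^{-k-1}.
\qedhere
\]
\end{proof}

\section{From upper bounds to lower bounds}

Fix $\alpha>0$ and a compact box $\Omega\subset\R^q$ on which
$\alpha\le\beta_k\le2\alpha$. Put
\[
X=N_{-33L},\qquad Y=N^{k-120L},\qquad\text{so that}\quad X^k/Y=N^{780L}.
\]
A \emph{target} is an integer $n$ with $\alpha(4X)^k\le n\le\alpha(16X)^k$.
Call $P$ \emph{separated} if $\|P(x)\|\ge N^{-3}$ for all integers
$1\le x\le17X$. Integrating in $\beta_k$ shows that most $P$ are separated.

\subsection{Decomposition into scales}
Fix a real even Schwartz function $\phi$ such that $\widehat\phi$ equals $1$
on $[-1/3,1/3]$, is supported in $(-2/3,2/3)$, and satisfies
$\sum_{h\in\Z}\widehat\phi(\xi-h)=1$. Then $\phi(0)=1$, and $\phi$ vanishes at
the other integers. For $W\ge1$ put
\[
f_{P,W}(u)=\frac{N^k}{|\cX|W}\sum_{\bx\in\cX}
\phi\Bigl(\frac{u-[P](\bx)}W\Bigr),\qquad g_{P,W}=f_{P,W}-f_{P,NW}.
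\]
At an integer $u$, the value $f_{P,1}(u)$ is non-zero only if $u=[P](\bx)$ for
some $\bx\in\cX$. The Fourier transform of $g_{P,W}$ is supported in
\begin{equation}\label{eq:band}
1/(3NW)\le|\lambda|\le2/(3W).
\end{equation}
If $P$ is flat, then \eqref{eq:sizeX} gives $g_{P,W}\ll D:=N^{226L}$.

Let $W_0=N^{k-J}$ and $W_1=N^{k-51L}$. The Fourier transform of
$f_{P,W_0}-f_{P,W_1}$ is supported in $N^{50L-k}\le|\lambda|\le N^{J-k}$,
where it is $\ll N^k(|S_P(\lambda)|+|\lambda|)$. For regular $P$ this
difference is therefore $O(1/N)$, and so
\begin{equation}\label{eq:telescope}
f_{P,1}=f_{P,W_1}+\sum_Wg_{P,W}+O(1/N).
\end{equation}
Here and below $W$ runs over the \emph{scales} $1,N,\dots,N^{k-J-1}$.

\subsection{The additional variables}
Partition $\Omega$ into \emph{cells} by a grid of side $N^{-780L}$. In each
cell $\cC$ fix a polynomial $P_\cC$, and make the following three choices.

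First, $f_{P_\cC,W_1}$ has integral $N^k$, and all but $o(N^k)$ of this comes
from $|u|\ll N^k$. So we can choose $u_0\ll N^k$ with
$f_{P_\cC,W_1}(u_0)\gg1$.

Secondly, for $1\le w\le k^2$, let the $w$-th \emph{group} consist of the
$20000L$ blocks $N_aI_j\cap\Z$ with
\[
-33L<a\le-13L,\qquad1000(w-1)<j\le1000w.
\]
Consider the tuples $\by$ consisting of one prime from each block $B$ of this
group. They satisfy $0\le P_\cC(\by)\le k\alpha X^k$. By pigeonholing, there
are $c_w\in[0,k\alpha X^k]$ and a set $\cY_w$ of such tuples with
\begin{equation}\label{eq:sizeY}
P_\cC(\by)=c_w+O(Y)\quad(\by\in\cY_w),\qquad
|\cY_w|\ge N^{-780L-1/2}\prod_BN_{a(B)}.
\end{equation}

Thirdly, for each target $n$ and each $w$, we choose a tuple
$\bz=\bz_{n,w}$ of $3120L$ primes greedily. Put $T_i=X^kN^{-i/4}$ and
$R_0=n-u_0-c_w\asymp T_0$. Given $R_{i-1}\asymp T_{i-1}$, let $z_i$ be the
largest prime with $P_\cC(z_i)\le R_{i-1}-T_i$, and put
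$R_i=R_{i-1}-P_\cC(z_i)$. Then $z_i\asymp T_{i-1}^{1/k}$ and
$N^{0.99}\le z_i\le17X$. Ingham's bound gives
\[
T_i\le R_i\le T_i+O(T_{i-1}z_i^{-1/3})\le2T_i,
\]
so the process continues. Since $T_{3120L}=Y$, we arrive at
$n-c_w-P_\cC(\bz)=u_0+O(Y)$.

For $P\in\cC$ we have $P-P_\cC\ll Y$ on $[0,17X]$. Since $\phi'$ is bounded,
it follows that for all $P\in\cC$ and $\by\in\cY_w$,
\begin{equation}\label{eq:mainterm}
f_{P,W_1}\bigl(n-[P](\by)-[P](\bz)\bigr)
=f_{P_\cC,W_1}(u_0)+O(N^kY/W_1^2)\gg1,
\end{equation}
because $N^kY/W_1^2=N^{-18L}$.

\subsection{Many groups rarely fail together}
It remains to control the averages
\[
A_w(P)=A_{\cC,n,W,w}(P)=\frac1{|\cY_w|}\sum_{\by\in\cY_w}
g_{P,W}\bigl(n-[P](\by)-[P](\bz_{n,w})\bigr).
\]
Put $K=\lfloor q/4000\rfloor$ and $M=N_{-13L}$.

\begin{prop}\label{prop:groups}
Fix a cell, a target $n$, a scale $W$ and a set $\cG$ of $K$ groups. Let $P_0$
be flat, and let
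\[
P=P_0+Q,\qquad Q(x)=WN^{14}\sum_{m\in\cM}b_m(x/M)^m.
\]
The probability that $P$ is separated and $|A_w(P)|>1/N$ for all $w\in\cG$ is
$O(N^{-3k})$.
\end{prop}

\begin{proof}
\emph{Step 1: the function $g_{P,W}$ hardly moves.}
For $0\le x\le N$ we have $Q(x)\ll WN^{14}(N/M)^{0.9k}=WN^{14-234L}$. If $P$
is separated, then for integers $1\le x\le N$,
\[
|\lfloor P(x)\rfloor-\lfloor P_0(x)\rfloor|\le2N^3|Q(x)|,
\]
since the left-hand side is at most $|Q(x)|+1$ and vanishes when
$|Q(x)|<N^{-3}$. Write $g=g_{P_0,W}$. The flatness of $P_0$ and the rapid
decay of $\phi'$ show that, for separated $P$,
\[
\sup|g_{P,W}-g|\ll DN^{17-234L}\le N^{-2}.
\]

\emph{Step 2: removing the integer parts.}
Let $\eta=N^{-3}/2$. Let $\chi$ be the convolution of $1_{[\eta,1-\eta]}$ with
a fixed smooth probability density rescaled to $[-\eta,\eta]$. If
$\|v\|\ge N^{-3}$ and $r\in\Z$, then $\chi(v-r)$ equals $1$ for
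$r=\lfloor v\rfloor$ and $0$ otherwise.

Write $\chi=\sum_{h\in\Z}\chi_h$, where
$\widehat\chi_h(\xi)=\widehat\chi(\xi)\widehat\phi(\xi-h)$, and put
$\kappa_h=(1+|h|)^{-1}(1+|h|/N^3)^{-k}$. The function $\widehat\chi_h$ and its
first two derivatives are $O(\kappa_h)$. Thus
\[
\chi_h(v)\ll\frac{\kappa_h}{1+v^2},\qquad\sum_h\kappa_h\ll\log N,\qquad
\sum_{|h|>N^4}\kappa_h\ll N^{-k}.
\]
Let $u$ index the coordinates of $(\by,\bz)$, and let $v=(v_u)$ list the
values of $P$ at these coordinates. For an integer vector $\bh=(h_u)$, put
$\kappa_\bh=\prod_u\kappa_{h_u}$ and
\[
F_\bh(v)=\frac1{D\kappa_\bh}\sum_{(r_u)}
g\Bigl(n-\sum_ur_u\Bigr)\prod_u\chi_{h_u}(v_u-r_u),
\]
the sum being over integer vectors. Then $F_\bh\ll1$ everywhere, and for
separated $P$,
\begin{equation}\label{eq:expand}
g\bigl(n-[P](\by)-[P](\bz)\bigr)
=D\sum_{\max|h_u|\le N^4}\kappa_\bh F_\bh(v)+O(N^{-2}).
\end{equation}

By Poisson summation,
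\[
\sum_{r\in\Z}e(-\lambda r)\chi_h(t-r)
=\sum_{l\in\Z}\widehat\chi_h(l-\lambda)\,e((l-\lambda)t).
\]
Together with Fourier inversion for $g$, this shows that $F_\bh(v)$ is the
integral of $e(\sum_u\xi_uv_u)$ against a finite complex measure. The measure
is carried by the set $\Xi_\bh$ of vectors with
\[
\xi_u=l_u-\lambda,\qquad l_u\in\Z,\qquad|\xi_u-h_u|<2/3,
\]
where $\lambda$ satisfies \eqref{eq:band}. This set lies on $O(1)$ line
segments of length $O(1/W)$. For the $\bh$ in \eqref{eq:expand}, its elements
satisfy
\begin{equation}\label{eq:types}
\frac1{3NW}\le|\xi_u|\le\frac1W\quad\text{if }h_u=0,\qquad
\frac13\le|\xi_u|\le2N^4\quad\text{if }h_u\ne0.
\end{equation}

\emph{Step 3: freezing half of the variables.}
For each $\bh$, select $10000L$ coordinates of $\by$ on which either all $h_u$
vanish (type $0$) or none does (type $1$). Call these coordinates \emph{free}.
Let $\Pi\ge N^{10000L}$ be the product of the corresponding numbers $N_a$. For
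each choice of values of the other coordinates, form
\[
B=\Pi^{-1}\sum F_\bh(v),
\]
where the sum is over the values of the free coordinates for which
$\by\in\cY_w$. Note that $B\ll1$. By Step 1, \eqref{eq:sizeY} and
\eqref{eq:expand}, for separated $P$ we have
\begin{equation}\label{eq:convex}
|A_w(P)|\le N^{1006L+1}\widetilde B_w+O(N^{-2}).
\end{equation}
Here $\widetilde B_w$ is a convex combination of the quantities $|B|$
belonging to the group $w$, with weights independent of $b$.

\emph{Step 4: a multilinear second moment.}
Choose any one such sum $B_w$ for each $w\in\cG$, with normalising factor
$\Pi_w$. We claim that
\begin{equation}\label{eq:claim}
\E\prod_{w\in\cG}|B_w|\ll N^{-2299LK}.
\end{equation}
There is $\cG'\subseteq\cG$ with $|\cG'|\ge K/2$ on which all the $B_w$ have
the same type. Bound $\E\prod_{w\in\cG'}|B_w|^2$ by the integral of this
product against $\prod_m\omega(b_m)\,db$, and expand the sums. This produces
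two copies of the free coordinates of each $w\in\cG'$. Each term of the
expansion is $O(\prod_{w\in\cG'}\Pi_w^{-2})$.

By the support condition on $\widehat\omega$, a term vanishes unless each of
its $2|\cG'|$ factors has a frequency vector, in the corresponding set
$\Xi_\bh$, such that
\begin{equation}\label{eq:resonance}
\sum_u\pm\,\xi_ux_u^m\ll\frac{M^m}{WN^{14}}\qquad(m\in\cM).
\end{equation}
Here $x_u$ runs over all coordinates of $(\by,\bz)$ in all the factors, and
the sign is negative for the conjugated factors. Since
$x_u^m\le(17X)^m\ll N^{400L}M^m$, condition \eqref{eq:resonance} persists when
each frequency vector is moved to a nearby point of a net in $\Xi_\bh$ of mesh
$N^{-400L-14}/W$. Such a net needs at most $N^{401L}$ points.

Fix the net points. The coordinates that are not free then contribute a fixed
number to each inequality. We apply Lemma \ref{lem:count} to the free
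coordinates, with $q'=q$ and $A=-13L$. There are at most $2000K\le q/2$ of
them on each level, and each occupied block holds exactly two. By
\eqref{eq:types}, the conditions on the coefficients and on the error hold
with $\theta=1/(3NW)$ for type $0$, and with $\theta=1/3$ for type $1$. So
there are $O(\prod_{w\in\cG'}\Pi_w)$ solutions, and
\[
\E\prod_{w\in\cG'}|B_w|^2\ll\prod_{w\in\cG'}\frac{N^{802L}}{\Pi_w}
\le N^{-9198L|\cG'|}\le N^{-4599LK}.
\]
Now \eqref{eq:claim} follows from Cauchy--Schwarz and the bound $B_w\ll1$ for
$w\notin\cG'$.

By multilinearity, \eqref{eq:claim} also holds with $\widetilde B_w$ in place
of $|B_w|$. On the event in the proposition, \eqref{eq:convex} gives
$\widetilde B_w\gg N^{-1006L-2}$ for all $w\in\cG$. By Markov's inequality,
that event has probability
\[
\ll N^{(1006L+2-2299L)K}\le N^{-1290LK}\le N^{-3k},
\]
since $LK\ge(13k/q)(q/5000)=13k/5000$.
\end{proof}

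\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:gaps}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A sum of $s$ terms that is at most $T$ involves only primes $\ll T^{1/k}$.
When $s\le k$ there are $o(T)$ such sums, so $H(P)\ge k+1$.

For the upper bound we use the reduction in \S\ref{ss:notation}. It is enough
to treat a box $\Omega$ as in the previous section, since countably many of
these cover the half-space $\beta_k>0$. For a cell $\cC$ and a scale $W$, let
$E_{\cC,W}$ be the set of separated $P\in\cC$ for which there are a target $n$
and $K$ groups $w$ with $|A_{\cC,n,W,w}(P)|>1/N$.

Apply \eqref{eq:fubini} to $E_{\cC,W}$, with $Q$ as in Proposition
\ref{prop:groups}. The coefficients of $Q$ are at most
$N^{q-J+14}\le N^{-780L}$ in modulus. Hence only those $P_0$ contribute that
lie in the grid cube of $\cC$ or in a neighbouring cube. There are
$O(X^k)=O(N^{2k})$ targets and $O(1)$ sets of groups. So Proposition
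\ref{prop:groups} gives $\Pr(P_0+Q\in E_{\cC,W})\ll N^{-k}$ when $P_0$ is
flat. For other $P_0$ we bound this probability by $1$. Each $P_0$ contributes
to at most $3^q$ cells, and Proposition \ref{prop:flat} yields
\[
\sum_W\sum_\cC|E_{\cC,W}|\ll N^{-k}+1/N\ll1/N.
\]
By Lemma \ref{lem:regular} and the Borel--Cantelli lemma, for almost every
$P\in\Omega$ the following holds for all large powers of two $N$: the
polynomial $P$ is regular and separated, and lies in no $E_{\cC,W}$.

Fix such a $P$, and let $n$ be a large integer. Doubling $N$ multiplies $X$ by
less than $4$, so $n$ is a target for some large $N$. Let $\cC$ be the cell
containing $P$. There are at most $k$ scales, and at each of them fewer than
$K$ groups have $|A_w(P)|>1/N$. Since $kK<k^2$, some group $w$ satisfies
$|A_w(P)|\le1/N$ at every scale. With $\bz=\bz_{n,w}$, equations
\eqref{eq:telescope} and \eqref{eq:mainterm} give
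\[
\frac1{|\cY_w|}\sum_{\by\in\cY_w}f_{P,1}\bigl(n-[P](\by)-[P](\bz)\bigr)\gg1.
\]
Hence $n=[P](\bx)+[P](\by)+[P](\bz)$ for some $\bx\in\cX$ and $\by\in\cY_w$.
The number of primes used is
\[
(k-100L)+20000L+3120L\le k+24000L,
\]
and it does not depend on $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
Apply Theorem \ref{thm:main} to $vP$ for each positive integer $v$. A
countable union of null sets is null, so for almost every choice of the top
coefficients we have $H(vP)\le s$ for all $v$. Take $v>(s+1)/\epsilon$. For
large $\nu$ there are primes with
$\lfloor v\nu\rfloor=\sum_{i\le s}\lfloor vP(p_i)\rfloor$, and then
$|\sum_{i\le s}P(p_i)-\nu|\le(s+1)/v<\epsilon$.
\end{proof}

\end{document}
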